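\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{Covering by Translates: Beyond the Greedy Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The greedy algorithm covers a finite group $G$ by at most $(\log k+1)|G|/k$ translates of any
given $k$-element subset. Bollob\'as, Janson and Riordan asked whether, in the worst case, the factor
$\log k+1$ is correct up to an additive constant. We show that it is not: it may always be
replaced by $\log k-\omega(1)$. In fact, no group is needed. Every weighted family of sets of size at
most $k$ has a subcover costing at most $\log k-\omega(1)$ times as much as the cheapest fractional
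cover. This improves the classical bounds of Lov\'asz and Chv\'atal by an unbounded amount,
and gives the same improvement in the classical bound on the domination number of a graph.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a $k$-element subset of a finite group $G$, and let $\tau(A,G)$ be the least number of left
translates of $A$ needed to cover $G$. Clearly $\tau(A,G)\ge |G|/k$, and arguments going back to
Lorentz~\cite{Lor} and Newman~\cite{New} show that $\tau(A,G)\le(\log k+1)|G|/k$. The same argument
was later applied to arbitrary families of sets by Johnson~\cite{Joh}, Stein~\cite{Ste},
Lov\'asz~\cite{Lov} and Chv\'atal~\cite{Chv}, and to dominating sets in graphs by Arnautov~\cite{Arn}
and Payan~\cite{Pay}. In each of these settings the leading term $\log k$ is best possible.

What about the second term? Write $\sigma_k$ for the supremum of $k\,\tau(A,G)/|G|$ over all finite
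groups $G$ and all $k$-sets $A\subset G$. Bollob\'as, Janson and Riordan~\cite[Section 4]{BJR} proved that
\[
\log k-O(\log\log k)\le \sigma_k\le \log k+1 .
\]
They asked for the order of $\log k-\sigma_k$, and in particular whether $\sigma_k=\log k-O(1)$.

Our purpose here is to answer this last question in the negative. Let $\log^*k$ be the
number of times that the logarithm must be applied to $k$ to reach a value that is at most $1$, and for
$k\ge2$ put
\[
f(k)=\log k-\tfrac14\log\log^*k+32 .
\]

\begin{theorem}\label{thm:groups}
Let $G$ be a finite group, and let $A$ be a subset of $G$ of size $k\ge 2$. Then
$\tau(A,G)\le f(k)|G|/k$. In particular, $\log k-\sigma_k\to\infty$.
\end{theorem}

Reducing modulo a large integer, we see also that for every set $A$ of $k$ integers there is a periodic set
$B$ of density at most $f(k)/k$ with $A+B=\mathbb Z$. We should say at once that our saving grows
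extremely slowly. It settles the yes-or-no question, but the exact order of $\log k-\sigma_k$ remains open.

Theorem~\ref{thm:groups} is a special case of a much more general statement. A {\em set system}
is a finite family $(S_i)_{i\in I}$ of sets, whose union is a finite non-empty set $V$, in which each $S_i$
has a cost $c_i>0$. For $W\subset V$, let $\tau(W)$ be the least total cost of a subfamily that covers $W$. A
{\em fractional cover} is a choice of weights $x_i\ge0$ with $\sum_{i:\,v\in S_i}x_i\ge1$ for every
$v\in V$. Its cost is $\sum_i c_ix_i$, and $\tau^*$ denotes the least cost of a fractional cover.

\begin{theorem}\label{thm:main}
Let $k\ge2$. If every set in a set system has at most $k$ elements, then $\tau(V)\le f(k)\tau^*$. Moreover,
a randomised polynomial-time algorithm finds a cover whose expected cost is at most $f(k)\tau^*$.
\end{theorem}

The proof needs only a bound on the average size of the sets, and so it also gives the following.

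\begin{corollary}\label{cor:dom}
Let $k\ge2$. Every graph with $n$ vertices and minimum degree at least $k-1$ has a dominating set of size at most
$f(k)n/k$.
\end{corollary}

Theorem~\ref{thm:main} should be compared with the bound $\tau(V)\le H(k)\tau^*$ of Lov\'asz and Chv\'atal, where
$H(k)=1+1/2+\dots+1/k$. There has been much work on beating the ratio $H(k)$, but all
the improvements known to us save a bounded amount, even when the cover is compared with $\tau(V)$
rather than with $\tau^*$. For unit costs, Duh and F\"urer~\cite{DF} achieved the ratio $H(k)-1/2$, and later work led
to the ratio $H(k)-0.6402+O(1/k)$ of F\"urer and Yu~\cite{FY}. For general costs, Hassin and Levin~\cite{HL}
obtained $H(k)-\Omega(k^{-8})$, and Gupta, Lee and Li~\cite{GLL} obtained $H(k)-\Omega((\log k)^2/k)$.
Slav\'ik's bound $\log|V|-\log\log|V|+O(1)$ for unit costs~\cite{Sla} is of no help when $|V|$ is much
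larger than $k$. In the other direction, Trevisan~\cite{Tre}, building on work of Feige~\cite{Fei}, showed
that it is NP-hard to achieve the ratio $\log k-C\log\log k$, for a suitable constant $C$.

Our proof follows a scheme that Bollob\'as, Leader and Tiba~\cite{BLT} used to show that large
sumsets can be recovered from medium-sized subsets. They pass along a nested sequence of subsets until a bounded monotone
quantity almost stops changing. At that step almost all sums are `popular', and so a small random sample does the
work of the whole set. For us the nested sets are the sets of points left uncovered by more and more random
translates, and the popular objects are the pairs of points that lie together in many translates (in an abelian
group, those whose difference is popular). At a step where little changes, almost all pairs turn out to be
{\em unpopular}, and this is what allows a small random sample of translates to finish the job. We do not use the theorems
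of~\cite{BLT} themselves.

Two further ideas are borrowed. In Section 3 we weight a configuration that survives a random
process by the reciprocal of its chance of survival, and control the total weight by a second moment. This device
belongs to the semi-random method of R\"odl~\cite{Rod}, and our use of it is close to that of Ford, Konyagin, Maynard,
Pomerance and Tao~\cite{FKMPT}. In Section 4 we use the size-bias coupling familiar from Stein's method
(see~\cite{BHJ}).

Section 2 contains the classical results that we use and sets up the random process. In Section 3 we
show how to beat the greedy bound when few pairs are popular. In Section 4 we find a time at which this
is the case, and deduce the results above. We end in Section 5 with some questions.

\vspace{5pt}
All logarithms are natural. We set $H(0)=0$, and we shall use the crude bounds $H(r)\le r$,
$H(r)\le2\sqrt r$ and $H(r)\le 1+\log(1+r)$.

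\section{Prerequisites}

We need two classical theorems. The first is the greedy bound, in the form proved by
Chv\'atal~\cite{Chv}.

\begin{theorem}\label{thm:chv}
Let $W\subset V$. For each $i$ let $S_i'\subset S_i$ and $y_i\ge0$, and suppose that
$\sum_{i:\,v\in S'_i}y_i\ge1$ for every $v\in W$. Then
\[
\tau(W)\le\sum_i c_iy_i\,H(|S_i'\cap W|),
\]
and the greedy algorithm, applied to the sets $S'_i\cap W$, finds a cover within this bound.
\end{theorem}

Indeed, if the cost of each greedily chosen set is shared equally among the new points that it covers, then the points
of $S'_i\cap W$ pay at most $c_iH(|S'_i\cap W|)$ between them. The second result is Tur\'an's theorem
(see, for example,~\cite{AS}).

\begin{theorem}\label{thm:turan}
A graph with $r\ge1$ vertices and $e$ edges has an independent set of size at least $r^2/(r+2e)$. One may be
found by repeatedly choosing a vertex of minimum degree and deleting it and its neighbours.
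\end{theorem}

It will be convenient to put fractional covers into a normal form. An {\em exact system} is a set system together with
weights $x_i>0$ such that every point has total weight exactly $1$. Any fractional cover can be made exact. To see this,
let $d_v\ge1$ be the total weight at $v$. As $\xi$ ranges over $(0,1]$, the set
$\{v\in S_i:\ \xi\le1/d_v\}$ takes at most $|S_i|+1$ values. Replace $S_i$ by these sets, giving each of them the cost $c_i$, and
weight $x_i$ times the measure of the set of $\xi$ that produce it. After discarding sets of weight zero we have an
exact system in which $\sum c_ix_i$ is unchanged. Any cover in the new system yields one in the old system that costs no more.

For an exact system we write $T=\sum_ic_ix_i$, and for numbers $g_i$ we define the average
\[
\langle g_i\rangle=\frac1T\sum_i c_ix_ig_i .
\]
For $J\subset V$, let $N(J)=\{i:\ S_i\cap J\ne\emptyset\}$, and put $N(v)=N(\{v\})$. For $I'\subset I$, let
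$x(I')=\sum_{i\in I'}x_i$. Thus $x(N(v))=1$ for every $v$. The {\em overlap} of two points is
\[
\rho(u,v)=x\big(N(u)\cap N(v)\big).
\]
Given $0<\eta\le1$, we call the pair $(u,v)$ {\em $\eta$-popular} if $\rho(u,v)\ge\eta$, and we write $q_\eta(Y)$ for the number
of $\eta$-popular ordered pairs in $Y\times Y$. Note that this count includes the pairs $(u,u)$.

Finally, here is the random process. Give each index $i$ an independent exponential clock of rate $x_i$, and
buy $S_i$ when its clock rings. Let $U_t$ be the set of points still uncovered at time $t$; we say that these points
{\em survive}. For every $J\subset V$ we have
\begin{equation}\label{eq:surv}
\Prob(J\subset U_t)=e^{-t\,x(N(J))},
\end{equation}
so that each point survives with probability $e^{-t}$. The expected amount spent by time $t$ is
$\sum_ic_i(1-e^{-x_it})\le tT$, and hence
\begin{equation}\label{eq:cost}
\tau(V)\le tT+\E\,\tau(U_t).
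\end{equation}
Since the clocks are memoryless, conditional on $U_s$ the set $U_{s+t}$ is distributed as the intersection of $U_s$ with an
independent copy of $U_t$.

\section{Covering when few pairs are popular}

Suppose that the sets $S_i\cap W$ have about $m$ elements on average. Theorem~\ref{thm:chv} then covers $W$ at a cost of
about $T\log m$. The next result saves about $T\log\mu$, provided that only a small proportion of the pairs in a
typical set are popular.

\begin{theorem}\label{thm:tool}
Let $\mu\ge2$ be an integer, let $m\ge\mu$ be real, and put $\eta=m^{-7\mu^2}$. Then in any exact system, for
every $W\subset V$, we have
\[
\frac{\tau(W)}{T}\le\log\frac m\mu+\frac{23}{m}\big\langle|S_i\cap W|\big\rangle
+\frac{4\mu}{\sqrt m}\big\langle q_\eta(S_i\cap W)^{1/4}\big\rangle .
\]
\end{theorem}

The idea is as follows. We cut most of each set into `blocks' of $\mu^2$ points, with no two points of a block
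forming a popular pair. We then run the process for time $\log(m/\mu)$, after which a typical set has about
$\mu$ surviving points. Very occasionally, however, an entire block survives. Since the partners of a point are
unpopular with it, they must vary a great deal from one of its blocks to another. It follows that a typical surviving point lies in its fair share of
surviving blocks. So we can cover most of the surviving points $\mu^2$ at a time rather than $\mu$ at a time, and this
is cheap enough that we can afford to cover them $\mu$ times over.

\begin{proof}
Put
\[
j=\mu^2,\qquad \gamma=m^{-2j},\qquad M=m^{4j+2},\qquad t=\log(m/\mu),\qquad s=\big\langle|S_i\cap W|\big\rangle .
\]
In this proof `popular' means $\eta$-popular.

We first remove the points that lie in too many large sets. Call $i$ {\em large} if $|S_i\cap W|>M$, and let
$W_0$ be the set of $v\in W$ for which the large indices in $N(v)$ have total weight at least $\gamma$. Apply
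Theorem~\ref{thm:chv} with $y_i=x_i/\gamma$ for large $i$, and $y_i=0$ otherwise. This gives
\begin{equation}\label{eq:W0}
\tau(W_0)\le\frac2\gamma\sum_{i\text{ large}}c_ix_i\sqrt{|S_i\cap W|}\le\frac{2Ts}{\gamma\sqrt M}=\frac{2Ts}{m}.
\end{equation}
It remains to cover $W_1=W\setminus W_0$.

Next we form the blocks. For each $i$, consider the graph on $S_i\cap W_1$ whose edges are the popular pairs of distinct points.
For as long as Theorem~\ref{thm:turan} guarantees an independent set of size at least $j$ in what is left of this graph, remove an independent set of size
exactly $j$, and call it a {\em block of $i$}. Let $R_i$ be the set of points left at the end. Then
$|R_i|^2\le j\,q_\eta(R_i)$, and so
\begin{equation}\label{eq:R}
|R_i|\le\mu\, q_\eta(S_i\cap W)^{1/2}.
\end{equation}
For $u\in W_1$, let $B(u)$ be the set of $i$ such that $u$ lies in a block of $i$, and let $w(u)=x(B(u))\le1$.

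Now run the process until time $t$, at an expected cost of at most $tT$. Then, independently for each $i$ and each
block $J$ of $i$ with $J\subset U_t$, buy $S_i$ with probability
\[
1-\exp\Big(-\frac{\mu x_ie^{-t}}{\Prob(J\subset U_t)}\Big).
\]
We call these the {\em extra} sets. Each block of $i$ contributes at most $\mu c_ix_ie^{-t}$ to their expected cost, and $i$ has at
most $|S_i\cap W|/j$ blocks. Hence the expected cost of the extra sets is at most
\begin{equation}\label{eq:extra}
\frac{\mu e^{-t}Ts}{j}=\frac{Ts}{m}.
\end{equation}

\vspace{5pt}
{\bf Claim.} {\em Let $u\in W_1$ satisfy $w(u)\ge1/2$. Conditional on $u\in U_t$, the probability that $u$ lies in no extra
set is at most $20/\mu$.}

\begin{proof}[Proof of the Claim]
Write $\Prob_u$, $\E_u$ and $\Var_u$ for probability, expectation and variance conditional on $u\in U_t$. For $i\in B(u)$
let $J_i$ be the block of $i$ containing $u$, and set
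\[
Z=\sum_{i\in B(u)}x_i\,\frac{{\bf 1}[J_i\subset U_t]}{\Prob_u(J_i\subset U_t)} .
\]
We have $\Prob_u(J_i\subset U_t)=e^t\,\Prob(J_i\subset U_t)$. So, given $U_t$, the probability that $u$ lies in no extra set is at most
$e^{-\mu Z}$. Clearly $\E_uZ=w(u)$, and by \eqref{eq:surv} we have
\[
\Var_uZ=\sum_{i,i'\in B(u)}x_ix_{i'}\big(e^{tz_{ii'}}-1\big),\qquad\text{where}\quad
z_{ii'}=x\Big(\big(N(J_i)\cap N(J_{i'})\big)\setminus N(u)\Big).
\]
Since $0\le z_{ii'}\le j$, convexity gives $e^{tz_{ii'}}-1\le (z_{ii'}/j)e^{tj}\le(z_{ii'}/j)m^j$. Also,
\[
z_{ii'}\le\sum_{v\in J_i\setminus\{u\}}\ \sum_{v'\in J_{i'}\setminus\{u\}}\rho(v,v').
\]
For $v\ne u$ let $p(v)$ be the total weight of those $i\in B(u)$ with $v\in J_i$, and put $p(u)=0$. Then
\begin{equation}\label{eq:var}
\Var_uZ\le\frac{m^j}{j}\sum_{v,v'}p(v)p(v')\rho(v,v').
\end{equation}

The function $p$ is supported on $W_1$, and $\sum_vp(v)\le j$. Moreover, if $p(v)>0$ then $u$ and $v$ are distinct points of some block, and so
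$p(v)\le\rho(u,v)<\eta$. Hence for every $v\in W_1$ we have
\[
\sum_{v'}p(v')\rho(v,v')=\sum_{i\in N(v)}x_i\sum_{v'\in S_i}p(v')\le\eta M+\gamma j\le(j+1)m^{-2j}.
\]
Here the first inequality holds because the inner sum is at most $\eta M$ when $i$ is not large and at most $j$ in any case, while
the large indices in $N(v)$ have weight less than $\gamma$. The second holds because $\eta M=m^{2-3j}\le m^{-2j}$.
Substituting into \eqref{eq:var}, and using $m\ge\mu\ge2$ and $j=\mu^2\ge4$, we obtain
\[
\Var_uZ\le(j+1)m^{-j}\le(\mu^2+1)\mu^{-4}\le1/\mu .
\]
By Chebyshev's inequality, $\Prob_u(Z<1/4)\le16/\mu$. Therefore
$\E_ue^{-\mu Z}\le16/\mu+e^{-\mu/4}\le20/\mu$, as claimed.
\end{proof}

Two kinds of points of $W_1$ may still be uncovered. Let $W_2$ be the set of $u\in W_1\cap U_t$ that have $w(u)\ge1/2$ and lie in no
extra set. By the Claim, each point lies in $W_2$ with probability at most $20e^{-t}/\mu=20/m$. So
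Theorem~\ref{thm:chv}, with $y_i=x_i$, gives
\begin{equation}\label{eq:W2}
\E\,\tau(W_2)\le\sum_ic_ix_i\,\E|S_i\cap W_2|\le\frac{20Ts}{m}.
\end{equation}

Let $W_3$ be the set of $u\in W_1\cap U_t$ with $w(u)<1/2$. For each such $u$, the indices $i$ with $u\in R_i$ have total
weight $1-w(u)>1/2$. So we may apply Theorem~\ref{thm:chv} with $S'_i=R_i$ and $y_i=2x_i$. By Jensen's inequality
and \eqref{eq:R},
\begin{equation}\label{eq:W3}
\E\,\tau(W_3)\le4T\,\E\big\langle|R_i\cap U_t|^{1/2}\big\rangle\le4T\big\langle(\mu|R_i|/m)^{1/2}\big\rangle
\le\frac{4\mu T}{\sqrt m}\big\langle q_\eta(S_i\cap W)^{1/4}\big\rangle .
\end{equation}

We have now covered all of $W$. Adding $tT$ to the bounds in \eqref{eq:W0}, \eqref{eq:extra}, \eqref{eq:W2} and
\eqref{eq:W3} gives Theorem~\ref{thm:tool}.
\end{proof}

If all overlaps are small to begin with, Theorem~\ref{thm:tool} can be applied directly.

\begin{corollary}\label{cor:small}
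Let $\mu\ge2$ be an integer and let $k\ge\mu^4$. Suppose that an exact system satisfies $\langle|S_i|\rangle\le k$, and that
$\rho(u,v)<\mu^{-28\mu^2}$ whenever $u\ne v$. Then $\tau(V)\le(\log k-\log\mu+27)T$.
\end{corollary}

\begin{proof}
Take $m=\mu^4$ and $W=U_t$, where $t=\log(k/m)$. Then $q_\eta(S_i\cap W)=|S_i\cap W|$ for each $i$, and
$\E\langle|S_i\cap W|\rangle\le m$. By Jensen's inequality, the last two terms in Theorem~\ref{thm:tool} have expectations at most $23$ and
$4$. Now apply \eqref{eq:cost}.
\end{proof}

\section{Proof of Theorems \ref{thm:groups} and \ref{thm:main}}

For a general system we have to find a time at which few surviving pairs are popular. It is not enough for this to be
true at time $0$: popular pairs tend to survive together, and so they may come to dominate. It is
also not enough to count them in expectation, since the expectation may be governed by very unlikely events.

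Instead, we watch the number of surviving points in a set $S_i$, divided by $ke^{-t}$. This is a non-negative martingale, so
the expectation of its square root is bounded and decreasing. Among many consecutive intervals of time there must therefore be one
on which this expectation hardly changes. The following lemma says that at the end of such an interval few pairs are popular, and
the longer the interval, the lower we may set the threshold for popularity. The reason is that conditioning on the survival
of a point $u$ protects the points that overlap with $u$. If these were numerous, the conditioning would noticeably increase the
number of survivors, and this cannot happen when that number is concentrated.

\begin{lemma}\label{lem:pop}
Let $Y$ be a set of points in an exact system, and let $\theta\ge1$. Put $X=|Y\cap U_\theta|$ and $a=\E X=e^{-\theta}|Y|$, and let
$Q=q_{1/\theta}(Y\cap U_\theta)$. Then
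\[
\E\,Q^{1/4}\le2\big(\sqrt a-\E\sqrt X\big)^{1/4}a^{3/8}.
\]
\end{lemma}

\begin{proof}
We may assume that $Y$ is non-empty. For $u\in Y$, let $U^u$ be the set of points that would survive until time $\theta$ if we ignored
the clocks in $N(u)$. Let $X_u=|Y\cap U^u|$, and let $Q_u$ be the number of $v\in Y\cap U^u$ with $\rho(u,v)\ge1/\theta$. The event
$u\in U_\theta$ has probability $e^{-\theta}$ and is independent of $U^u$, and on this event $U^u=U_\theta$. Hence, for any function
$g$,
\begin{equation}\label{eq:bias}
e^{-\theta}\sum_{u\in Y}\E\,g(X_u)=\E\big[Xg(X)\big]\qquad\text{and}\qquad
e^{-\theta}\sum_{u\in Y}\E\big[Q_u\,g(X_u)\big]=\E\big[Q\,g(X)\big].
\end{equation}

We always have $U_\theta\subset U^u$. Conditional on $U^u$, a point $v\in U^u$ lies in $U_\theta$ with probability $e^{-\theta\rho(u,v)}$, which is less
than $1/2$ when $\rho(u,v)\ge1/\theta$. Thus
\[
\E[X\mid U^u]\le X_u-Q_u/2 .
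\]
The function $\psi(z)=z/(z+a)$ is increasing and concave on $[0,\infty)$, so that
$\psi(X)\le\psi(X_u)+\psi'(X_u)(X-X_u)$. Taking expectations gives
\[
\E\,\psi(X)\le\E\,\psi(X_u)-\tfrac12\,\E\big[Q_u\psi'(X_u)\big].
\]
Multiply this by $e^{-\theta}$, sum over $u\in Y$, and use \eqref{eq:bias}. Since $\psi'(z)=a/(z+a)^2$, we obtain
\begin{eqnarray*}
\frac a2\,\E\frac{Q}{(X+a)^2}&\le&\E\big[(X-a)\psi(X)\big]=\E\big[(X-a)(\psi(X)-\tfrac12)\big]
=\E\frac{(X-a)^2}{2(X+a)}\\
&\le&\E\big(\sqrt X-\sqrt a\big)^2=2\sqrt a\,\big(\sqrt a-\E\sqrt X\big).
\end{eqnarray*}
Here the first and last equalities use $\E X=a$, and the second inequality uses $(\sqrt X+\sqrt a)^2\le2(X+a)$.
Finally, two applications of the Cauchy--Schwarz inequality give
\[
\E\,Q^{1/4}\le\Big(\E\frac{Q}{(X+a)^2}\Big)^{1/4}\big(\E(X+a)\big)^{1/2}
\le\Big(\frac{4(\sqrt a-\E\sqrt X)}{\sqrt a}\Big)^{1/4}(2a)^{1/2},
\]
which is the required bound.
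\end{proof}

All the results in the Introduction will follow from the next theorem.

\begin{theorem}\label{thm:exact}
Let $k\ge2$. Every exact system with $\langle|S_i|\rangle\le k$ satisfies $\tau(V)\le f(k)T$.
\end{theorem}

\begin{proof}
Let $\ell=\log^*k$. If $\ell<243$ then $f(k)\ge\log k+30$, while Theorem~\ref{thm:chv} and Jensen's inequality give
$\tau(V)\le(1+\log(1+k))T\le(\log k+2)T$. So we may assume that $\ell\ge243$. Put
\[
\mu=\big\lfloor(\ell/3)^{1/4}\big\rfloor\ge3,\qquad j=\mu^2,\qquad L=\mu^4 .
\]
As $\mu\ge\frac12(\ell/3)^{1/4}$, we have $\log\mu\ge\frac14\log\ell-1$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\tau(V)\le(\log k-\log\mu+31)T .
\end{equation}
Define $m_0=\mu$, and for $r\ge0$ define
\[
\theta_r=m_r^{7j}\qquad\text{and}\qquad m_{r+1}=m_re^{\theta_r}.
\]

\vspace{5pt}
{\bf Claim A.} {\em We have $m_L<k$.}

\begin{proof}[Proof of Claim A]
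Let $y_r=m_r^{8j}$. Since $m_r^j\ge3^j\ge16j$, we have
\[
\log y_{r+1}=\log y_r+8j\,y_r/m_r^j\le y_r/2+y_r/2=y_r .
\]
Also $\log\log y_0\le\log(8\mu^3)\le3\mu$, so that $\log^*y_0\le 2+3\mu\le\mu^4$. Hence
$\log^*m_L\le\log^*y_L\le L+\mu^4=2\mu^4<\ell$.
\end{proof}

For $0\le r\le L$ we may thus define the time $t_r=\log(k/m_r)>0$. Note that these times decrease with $r$, and that $t_r=t_{r+1}+\theta_r$. For each $r$ we have
\begin{equation}\label{eq:mean}
\E\big\langle|S_i\cap U_{t_r}|\big\rangle=e^{-t_r}\langle|S_i|\rangle\le m_r .
\end{equation}

\vspace{5pt}
{\bf Claim B.} {\em There is an $r$ with $0\le r<L$ such that}
\[
\E\big\langle q_{1/\theta_r}(S_i\cap U_{t_r})^{1/4}\big\rangle\le2\sqrt{m_r}/\mu .
\]

\begin{proof}[Proof of Claim B]
For $0\le r\le L$, let
\[
\Phi_r=\E\big\langle\big(|S_i\cap U_{t_r}|/m_r\big)^{1/2}\big\rangle .
\]
By \eqref{eq:mean} and Jensen's inequality, $0\le\Phi_r\le1$. So there is an $r<L$ with $\Phi_{r+1}-\Phi_r\le1/L$. Fix this $r$,
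and put
\[
\alpha_i=\big(|S_i\cap U_{t_{r+1}}|/m_{r+1}\big)^{1/2}\qquad\text{and}\qquad
\beta_i=\E\Big[\big(|S_i\cap U_{t_r}|/m_r\big)^{1/2}\Bigm|U_{t_{r+1}}\Big].
\]
Condition on $U_{t_{r+1}}$, and apply Lemma~\ref{lem:pop} with $Y=S_i\cap U_{t_{r+1}}$ and $\theta=\theta_r$. In the notation of
that lemma we have $\sqrt a=\alpha_i\sqrt{m_r}$ and $\E\sqrt X=\beta_i\sqrt{m_r}$. Thus $\beta_i\le\alpha_i$, and
\[
\E\big[q_{1/\theta_r}(S_i\cap U_{t_r})^{1/4}\bigm|U_{t_{r+1}}\big]\le2\sqrt{m_r}\,(\alpha_i-\beta_i)^{1/4}\alpha_i^{3/4}.
\]
Now $\E\langle\alpha_i\rangle=\Phi_{r+1}$ and $\E\langle\beta_i\rangle=\Phi_r$. Averaging over $i$ and $U_{t_{r+1}}$, and using H\"older's
inequality, we conclude that
\[
\E\big\langle q_{1/\theta_r}(S_i\cap U_{t_r})^{1/4}\big\rangle\le2\sqrt{m_r}\,(\Phi_{r+1}-\Phi_r)^{1/4}\Phi_{r+1}^{3/4}\le2\sqrt{m_r}/\mu .\qedhere
\]
\end{proof}

Take $r$ as in Claim B, and apply Theorem~\ref{thm:tool} with $m=m_r$ and $W=U_{t_r}$. The value of $\eta$ there is precisely
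$1/\theta_r$. So \eqref{eq:mean} and Claim B give
\[
\E\,\tau(U_{t_r})\le\big(\log(m_r/\mu)+23+8\big)T .
\]
Since $t_r+\log(m_r/\mu)=\log k-\log\mu$, inequality \eqref{eq:goal} now follows from \eqref{eq:cost}. This proves Theorem~\ref{thm:exact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a fractional cover of cost $\tau^*$, and make it exact as in Section 2. The new sets still have at most $k$ elements, and
$T=\tau^*$, so Theorem~\ref{thm:exact} gives the inequality.

For the algorithm, we find the fractional cover by linear programming. If $\log^*k<243$ we use the greedy algorithm. Otherwise, for each $r<L$, we run the process until time
$t_r$ and then carry out the construction in the proof of Theorem~\ref{thm:tool}. This involves only computing overlaps,
sampling independent events whose probabilities are given by explicit formulae, and running the algorithms in Theorems~\ref{thm:chv} and~\ref{thm:turan}. We output the cheapest of
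the $L$ covers obtained. Its expected cost is at most that of the cover for the value of $r$ in Claim B, which we have bounded by $f(k)\tau^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups} and Corollary~\ref{cor:dom}]
For Theorem~\ref{thm:groups}, give each of the sets $gA$, for $g\in G$, cost $1$ and weight $1/k$. This is an exact system with
$T=|G|/k$ in which every set has size $k$, so Theorem~\ref{thm:exact} applies.

For Corollary~\ref{cor:dom}, give the closed neighbourhood of each vertex cost $1$ and weight $1/k$. This is a fractional cover of the
vertex set, of cost $n/k$. After making it exact we have $T=n/k$ and $\sum_ix_i|S_i|=n$. Hence
$\langle|S_i|\rangle=k$, and again Theorem~\ref{thm:exact} applies.
\end{proof}

\section{Open problems}

Theorem~\ref{thm:groups} and the lower bound of Bollob\'as, Janson and Riordan place $\log k-\sigma_k$ between constant multiples of
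$\log\log^*k$ and $\log\log k$, for large $k$. There is some evidence for the larger value. Suppose that $\varepsilon>0$ is fixed, and that no element of $G$
other than the identity has more than $k^{1-\varepsilon}$ representations as $a^{-1}b$ with $a,b\in A$. Then distinct points have overlap at most
$k^{-\varepsilon}$, and Corollary~\ref{cor:small} gives a saving of $(\frac12-o(1))\log\log k$. This applies, for example, to Sidon sets.

\vspace{5pt}
{\bf Question 1. }{\em
Is there a constant $c>0$ such that $\sigma_k\le\log k-c\log\log k$ for all large $k$? Does such a bound hold at least for
subsets of abelian groups?
}

\vspace{5pt}
The reason for the slow growth of our saving is easy to locate. In Theorem~\ref{thm:tool} a given block survives with probability about
$(\mu/m)^{\mu^2}$, and so the threshold $\eta$ has to be smaller than this. As a result, each time interval in Section 4 is exponentially
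longer than the one that follows it. To do substantially better by this method, one would have to exploit all the possible blocks in a set at once. For general set
systems, even the following would be interesting.

\vspace{5pt}
{\bf Question 2. }{\em
Is there a constant $c>0$ such that, for all large $k$, every set system whose sets have at most $k$ elements satisfies
$\tau(V)\le(\log k-c\log\log\log k)\tau^*$?
}

\vspace{5pt}
Lastly, the cheapest covers may be harder to find than to prove to exist.

\vspace{5pt}
{\bf Question 3. }{\em
Is there a polynomial-time algorithm that finds a cover of cost at most $(\log k-c\log\log k)\tau(V)$, for some constant $c>0$ and all large $k$?
}

\end{document}
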